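\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Finiteness up to Luttinger surgery]{Finiteness of symplectic fillings and Lefschetz fibrations up to Luttinger surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Luttinger surgery, Lefschetz fibration, Seifert $3$-manifold, symplectic filling}

\begin{abstract}
A planar contact $3$-manifold can have infinitely many minimal symplectic fillings. We prove that all of them arise from finitely many by Luttinger surgeries. This applies to every Seifert $3$-manifold whose central weight is at least its number of arms, with the canonical contact structure, including the cases where rational blowdowns do not suffice. The result follows from a symplectic counterpart of the Parshin--Arakelov finiteness theorem: Lefschetz fibrations with a given fiber of negative Euler characteristic, a given base and a given number of singular fibers form finitely many classes under Luttinger surgery and symplectic deformation.
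\end{abstract}

\maketitle

\section{Introduction}

The symplectic fillings of a contact $3$-manifold are usually studied in two steps: one lists them, and then one looks for surgeries that produce the list. Both steps are complete for lens spaces with their canonical contact structures. P.~Lisca~\cite{Lis} classified the minimal fillings, and M.~Bhupal and B.~Ozbagci~\cite{BOz} obtained each of them from the minimal resolution by rational blowdowns.

The next case is a Seifert $3$-manifold $Y(-b;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n))$, viewed as the link of a weighted homogeneous surface singularity. H.~Choi and J.~Park~\cite{CP} proved that rational blowdowns still give every minimal filling when $b\geq n+3$. This description breaks down for smaller $b$. For $b=n+2$, L.~Starkston~\cite{Sta} found fillings that rational blowdowns do not reach. For $b=n+1$, O.~Plamenevskaya and L.~Starkston~\cite{PS} found fillings that are not even Milnor fibers.

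Whenever $b\geq n$, the canonical contact structure is \emph{planar}, that is, supported by an open book with pages of genus zero~\cite{GM,PS}. C.~Wendl~\cite{Wen} showed that the minimal fillings of a planar contact manifold are Lefschetz fibrations with the given page as fiber, and this bounds their Euler characteristics~\cite{Kal,Pla}. Nevertheless, R.~\.I.~Baykur~\cite{Ba2} recently found planar contact $3$-manifolds with infinitely many non-homeomorphic Stein fillings. B.~Ozbagci~\cite{Oz} gave further infinite families, some of them built by Luttinger twists along a Klein bottle. Hence there is no finite list in general, and one would like to know which surgeries account for the infinite families.

We show that a single kind of surgery accounts for all of them. Call two symplectic $4$-manifolds \emph{Luttinger equivalent} if they are related by a finite sequence of symplectomorphisms, symplectic deformations, and Luttinger surgeries along embedded Lagrangian tori in the interior.

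\begin{thm}\label{thm1}
Every planar contact $3$-manifold has finitely many minimal symplectic fillings $W_1,\dots,W_r$ such that each of its minimal symplectic fillings is Luttinger equivalent to some $W_i$.
\end{thm}

\begin{cor}\label{cor}
The minimal symplectic fillings of $Y(-b;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n))$ with $b\geq n$ and the canonical contact structure form finitely many Luttinger equivalence classes. The same holds for the link of any rational surface singularity with reduced fundamental cycle.
\end{cor}

Planarity serves only to provide a fibration with boundedly many singular fibers. By the theorem of A.~Parshin and S.~Arakelov~\cite{Par,Ara}, there are finitely many non-isotrivial holomorphic families of curves of a given genus $g\geq2$ over a given curve, with a given set of singular values. Twisted fiber sums show that nothing of the sort holds for symplectic Lefschetz fibrations~\cite{Smi,OS}. Our main result is that Luttinger surgery restores finiteness.

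\begin{thm}\label{thm2}
Let $S$ be a compact connected oriented surface with $\chi(S)<0$, and let $n\geq0$.
\begin{enumerate}
\item Suppose that $S$ is closed, and fix a closed oriented surface $B$. The relatively minimal Lefschetz fibrations over $B$ with fiber $S$ and $n$ critical points form finitely many Luttinger equivalence classes.
\item Suppose that $\partial S\neq\emptyset$, and fix $\varphi\in\Mod(S)$. The fillings given by the factorizations of $\varphi$ into $n$ positive Dehn twists form finitely many Luttinger equivalence classes.
\end{enumerate}
\end{thm}

For planar pages the surgeries can be read off from the monodromy. A \emph{partial conjugation} replaces a factorization $(t_1,\dots,t_n)$ by
$$(zt_1z^{-1},\dots,zt_jz^{-1},t_{j+1},\dots,t_n),$$
where $1\leq j\leq n$ and $z$ commutes with $t_1\cdots t_j$.

\begin{thm}\label{thm3}
Let $S$ be a planar surface and $\varphi\in\Mod(S)$. The factorizations of $\varphi$ into positive Dehn twists form finitely many classes under Hurwitz moves and partial conjugations.
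\end{thm}

\begin{remark}
D.~Auroux~\cite{Aur} asked whether symplectic $4$-manifolds with the same basic invariants are always related by Luttinger surgeries; see also~\cite{ADK}. Baykur~\cite{Ba1} showed that the corresponding statement for partial conjugations is false. Theorem~\ref{thm2} does not settle Auroux's question. It gives finitely many classes, rather than one, once the size of a fibration is fixed. We also do not determine the fillings $W_i$ in Theorem~\ref{thm1}.
\end{remark}

The closest earlier result is the theorem of B.~Bowditch~\cite{Bo3} that there are finitely many atoroidal surface bundles with a given fiber and base. There the monodromy is purely pseudo-Anosov, and no surgery is needed. We must instead deal with parts of the base over which a subsurface of the fiber is preserved. Such parts overlap one another, and a single part may overlap itself.

Our strategy is to cover the base with boundedly many patches, each carrying a curve in the fiber, until the curves determine the fibration. At each stage we consider the largest subsurfaces that the curves miss. We reglue the corresponding pieces of the $4$-manifold so that their monodromy becomes short in the curve graph, and then we add curves inside them. Every regluing takes place along a hypersurface with closed characteristics, and is therefore a sequence of Luttinger surgeries. The shortening step follows the minimal diagrams of A.~Ol'shanskii~\cite{Ols} and the shortening argument of E.~Rips and Z.~Sela~\cite{RS}. The step that adds curves uses an idea of R.~Webb~\cite{Web}.

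\section{Preliminaries}

Throughout, $S$ is a compact connected oriented surface with $\chi(S)<0$, and $\Mod(S)$ is its mapping class group relative to the boundary. We refer to~\cite{FM} for standard facts about surfaces.

\subsection{Lefschetz fibrations and symplectic fillings}\label{sec-LF}

Let $f\colon X\to B$ be a Lefschetz fibration with fiber $S$. Either $S$ and $B$ are closed, or $\partial S\neq\emptyset$, $B$ is a disk and the horizontal boundary is trivialized. Each singular fiber has one critical point, and vanishing cycles are homotopically nontrivial. Since $\chi(S)<0$, the fibration is determined up to isomorphism by its monodromy.

A \emph{fiber form} is a closed $2$-form $\eta$ that is positive on the fibers, tames the local complex structure at each critical point, and is pulled back from a collar of $\partial S$ near the horizontal boundary. Let $\sigma$ be an area form on $B$. For large $K$ the form $\eta+Kf^*\sigma$ is symplectic. If $B$ is a disk, it is a weak filling of the contact structure supported by the boundary open book. Its deformation class does not depend on the choices~\cite{GS,Gom,LVW}, and this is the symplectic structure meant in Theorem~\ref{thm2}.

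We use the following form of the Thurston--Gompf construction~\cite[proof of Theorem 10.2.18]{GS}.
\begin{itemize}
\item[(TG)] Let $\zeta$ be a closed $2$-form that is standard near the horizontal boundary and has positive integral on each irreducible component of each fiber. Suppose that $\zeta$ is positive on the fibers over a compact set $B_0$ of regular values. Then some fiber form equals $\zeta$ over a neighborhood of $B_0$.
\end{itemize}
Indeed, that construction patches local fiber forms $\zeta+d\beta_\alpha$ by a partition of unity on $B$, and we may take $\beta_\alpha=0$ near $B_0$.

Deformations of fillings are taken through weak fillings. In the planar case all forms that occur are exact near the boundary~\cite{Etn}, so they can be made convex in a collar~\cite{Eli}.

\subsection{Luttinger surgery}

Let $H$ be a compact hypersurface in the interior of a symplectic $4$-manifold $(X,\omega)$. Let $\psi$ be a diffeomorphism of $H$ that preserves $\omega|_H$ and is the identity near $\partial H$. By the coisotropic neighborhood theorem, $\psi$ extends to a symplectomorphism of a collar, uniquely up to isotopy. Hence cutting along $H$ and regluing by $\psi$ gives a symplectic manifold $X_\psi$. An isotopy of $\psi$ through such maps gives a deformation of $X_\psi$.

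The basic example is $H=(\R/\Z)^2\times[-1,1]$ with
\begin{equation}\label{eq-lut}
\omega|_H=dx_1\wedge dy,\qquad \psi(x_1,x_2,y)=(x_1\pm\kappa(y),x_2,y),
\end{equation}
where $\kappa$ increases from $0$ to $1$. This is a Luttinger surgery along the torus $\{y=0\}$~\cite{Lut,ADK}.

\begin{lem}\label{lem-reglue}
Suppose that $H$ is a principal circle bundle over a surface $O$, each component of which has boundary, and that $\omega|_H$ is the pullback of an area form on $O$. If $\psi$ commutes with the circle action, then $X_\psi$ is Luttinger equivalent to $X$.
\end{lem}

\begin{proof}
Write $H=O\times S^1$ and $\psi(p,\theta)=(\bar\psi(p),\theta+h(p))$. By Moser's argument, the isotopy classes of such maps form the group $H^1(O,\partial O;\Z)\rtimes\Mod(O)$.

Choose area coordinates $(x_1,y)$ near a simple closed curve in $O$, and put
$$\tau(x_1,y,\theta)=(x_1+\kappa(y),y,\theta),\qquad \tau'(x_1,y,\theta)=(x_1+\kappa(y),y,\theta+\kappa(y)).$$
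Both maps have the form \eqref{eq-lut}, with $x_2=\theta$ and $x_2=\theta-x_1$ respectively. As the curve varies, the maps $\tau$ generate $\Mod(O)$, and the maps $\tau'\tau^{-1}$ generate $H^1(O,\partial O;\Z)\cong H_1(O;\Z)$. Thus $\psi$ is isotopic to a product of such maps and their inverses.

A collar of $H$ has the form $\omega|_H+ds\wedge d\theta$. We can therefore reglue by the successive factors along parallel copies of $H$.
\end{proof}

\subsection{Curves on surfaces}

A \emph{curve} is an isotopy class of homotopically nontrivial simple closed curves, possibly parallel to the boundary. Equal curves are regarded as disjoint. Finite sets of curves with bounded cardinality and bounded intersection numbers form finitely many orbits under the mapping class group.

A \emph{domain} is an isotopy class of connected essential subsurfaces $Z\subset S$ with $\chi(Z)<0$. If $Z$ has genus $g$ and $b$ boundary components, its complexity is $\xi(Z)=3g-3+b$. A curve \emph{cuts} $Z$ if it cannot be isotoped off the interior of $Z$.

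Let $\xi(Z)\geq1$. We write $\C(Z)$ for the graph of non-peripheral curves of $Z$, which is the Farey graph if $\xi(Z)=1$, and $d$ for its metric. The mapping class group $\Mod^\circ(Z)$ of the interior of $Z$ acts on $\C(Z)$. We need the following facts.
\begin{itemize}
\item[(C1)] The graph $\C(Z)$ is $\delta$-hyperbolic~\cite{MM1}, and the action is acylindrical~\cite{Bo2}. That is, for each $r$ there are $R_0$ and $M$ such that, given two vertices at distance at least $R_0$, at most $M$ elements move both by at most $r$. For the Farey graph both statements are elementary.
\item[(C2)] Disjoint curves that cut a subsurface $V$, possibly an annulus, have projection distance $d_V\leq3$~\cite{MM2}. A bound on $d_V(a,a')$ for all $V\subseteq Z$ gives a bound on $i(a,a')$~\cite{CR}, \cite[Theorem 2.10]{Wat}.
\item[(C3)] If $\xi(Z)\geq2$, there is a constant $R_1$ with the following property~\cite[Section 4]{Bo1}. For curves $a,a'$ of $Z$ with $I=i(a,a')>0$, some curve $w$ within $R_1$ of a geodesic from $a$ to $a'$ satisfies
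$$i(w,c)\leq R_1\bigl(i(a,c)+i(a',c)\bigr)/\sqrt I\quad\text{for every curve }c.$$
\item[(C4)] If $a$ cuts $Z$, then surgery along $\partial Z$ gives a vertex $b$ of $\C(Z)$, called a projection of $a$, with $i(b,c)\leq2i(a,c)+i(\partial Z,c)$ for every curve $c$.
\end{itemize}

Represent an element $g\in\Mod^\circ(Z)$ of finite order by a periodic diffeomorphism of $Z$. Remove an invariant collar of $\partial Z$. Remove also small invariant disks around the points with nontrivial stabilizer and around the points of one free orbit. The group $\langle g\rangle$ acts freely on the resulting surface $Z_g$. Let $L(g)$ be the group of diffeomorphisms of $Z_g$ that commute with $g$ and are the identity near $\partial Z_g$. We extend them to $Z$ by the identity.

The next lemma is close to a result of R.~Tang~\cite{Tan} on regular covers.

\begin{lem}\label{lem-periodic}
For each $r$ there is $R$, depending only on $r$ and the type of $Z$, with the following property. If $g$ has finite order and moves vertices $v,v'\in\C(Z)$ by at most $r$, then $d(v,zv')\leq R$ for some $z\in L(g)$.
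\end{lem}

\begin{proof}
There are finitely many conjugacy classes of elements of finite order, so we may fix $g$. We first find a curve $w$ at bounded distance from $v$ such that all $i(w,g^jw)$ are bounded. If the curves $g^jv$ are pairwise disjoint, take $w=v$. Assume that they are not.

If $\xi(Z)=1$, then $g$ rotates the Farey tessellation about an edge or a triangle. A geodesic from $v$ to $gv$ contains a vertex of this edge or triangle, and we take that vertex for $w$.

If $\xi(Z)\geq2$, choose $a,a'$ in the orbit of $v$ with $I=i(a,a')$ maximal, and take $w$ from (C3). Then $i(w,c)\leq2R_1\sqrt I$ for every $c$ in the orbit. The orbit is invariant, so the same bound holds for $g^jw$. Applying (C3) with $c=g^jw$ gives $i(w,g^jw)\leq4R_1^2$.

Now realize $w$ by a geodesic in a $g$-invariant hyperbolic metric, and perturb it into $Z_g$. Its image in $O=Z_g/\langle g\rangle$ is an immersed curve with boundedly many double points. Such curves form finitely many $\Mod(O)$-orbits, and a subgroup of finite index in $\Mod(O)$ lifts to $L(g)$. Hence $w$ lies in one of finitely many $L(g)$-orbits. Consequently, a fixed bounded subset of $\C(Z)$ contains $L(g)$-translates of both $v$ and $v'$.
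\end{proof}

The following is a variant of the isoperimetric inequality for the curve complex~\cite{Web}. We include a proof, based on Webb's idea of tightening a loop, because we also need the cases of low complexity.

\begin{lem}\label{lem-fill}
Label the vertices of a polygon with $L\geq3$ sides by vertices of $\C(Z)$, so that consecutive labels intersect at most $K$ times. Then the labeling extends to a triangulation of the polygon with no new boundary vertices. The number of triangles and the intersection numbers of adjacent labels are bounded in terms of $L$, $K$ and the type of $Z$.
\end{lem}

\begin{proof}
Pairs of curves that intersect at most $K$ times form finitely many orbits. By placing a triangulated polygon of bounded size along each side, we reduce to a loop $(a_1,\dots,a_L)$ whose consecutive terms are equal or adjacent in $\C(Z)$. We use induction on $L$, the case $L=3$ being clear. In the Farey graph a longer loop has two non-consecutive terms that are equal or adjacent, and we cut along that diagonal. So let $\xi(Z)\geq2$.

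Suppose that $a,a'$ intersect and have a common neighbor. Write $\partial(a,a')$ for a non-peripheral boundary curve of the subsurface that they fill. It misses every curve and every subsurface that both $a$ and $a'$ miss. Thus a loop of length four is coned off by $a_1$ or by $\partial(a_1,a_3)$.

Let $L\geq5$. Call a loop \emph{reducible} if some curve $c$ is disjoint from the terms at a set of positions that is not contained in three consecutive positions. Such a set contains either two positions at cyclic distance at least three, or positions $i-1,i+1$ and a third position other than $i$. Joining these positions to a new vertex labeled $c$ cuts the loop into two or three shorter loops, and induction applies.

For $i=1,\dots,L$ in turn, stop if the current loop is reducible. Otherwise replace its $i$-th term by $\partial(a_{i-1},a_{i+1})$, formed from the current neighbors. Each replacement cuts off a loop of length four. We may thus assume that all $L$ steps are carried out and that all the loops, including the last, are irreducible.

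Fix a proper subsurface $V\subset Z$. We claim that the terms of the last loop that cut $V$ are connected to each other in $\C(Z)$ through curves that cut $V$ and occur in the process. By irreducibility, the positions that miss $V$ lie among three consecutive ones. The claim is clear unless they are exactly $i-1$ and $i+1$.

In that case, just after step $i$, one of the positions $i\pm1$ cuts $V$, because position $i$ does. Consider the last loop in which this is so. By symmetry, suppose that the next step changes position $i+1$. From then on, both positions $i\pm1$ miss $V$. By irreducibility, the $L-3\geq2$ positions outside $\{i-1,i,i+1\}$ cut $V$ in this loop and in all later ones. The old term at position $i+1$ cuts $V$ and joins position $i$ to position $i+2$. Later steps change the outside positions one at a time, so these stay in the same connected component. This proves the claim.

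At most $2L$ curves occur in the process. Hence all projection distances between terms of the last loop are at most $6L$. By (C2), their intersection numbers are bounded, and we triangulate the last loop by diagonals.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}

Let $F$ be obtained from $B$ by removing a small open disk around each critical value, and one more disk if $B$ is closed. Then $\partial F\neq\emptyset$, and $X$ restricts to an $S$-bundle over $F$. There are finitely many possibilities for the conjugacy classes of its monodromies along $\partial F$, and \emph{we fix these classes from now on}. Isomorphisms of bundles may cover any orientation-preserving diffeomorphism of $F$ that preserves each boundary component.

\subsection{Twists and shears}

The curves in the fibers form a covering space of $F$, and so do the domains. We realize them by geodesics for a fiberwise hyperbolic metric. If $\partial S\neq\emptyset$, we regard $S$ as a convex core with collars attached, so that peripheral geodesics lie in the interior.

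A \emph{block} consists of a compact connected surface $N$ with boundary, an immersion $\iota\colon N\to\operatorname{int}F$, and a continuous choice of a domain $Z_q$ in the fiber over $\iota(q)$. We require $Z_q$ and $Z_{q'}$ to have disjoint interiors whenever $q\neq q'$ and $\iota(q)=\iota(q')$. After a slight shrinking, the domains sweep out an embedded $Z$-bundle $X_N\subset X$ over $N$. We use three moves.

\smallskip
\emph{Shear.} Let $N'\to N$ be the covering whose points are the boundary circles of the $Z_q$. These circles sweep out a hypersurface $H$, which we trivialize as $N'\times S^1$. Let $\phi$ be a diffeomorphism of $N$ with a lift $\phi'$ to $N'$, both equal to the identity near the boundary. Compose the projection $X_N\to N$ with $\phi$, and reglue $X_N$ along $H$ by $\phi'\times\mathrm{id}$. The admissible $\phi$ form a subgroup of finite index in $\Mod(N)$. If $Z=S$ is closed, then $H$ is empty and only the projection changes.

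\smallskip
\emph{Periodic twist.} Let $\gamma\subset\operatorname{int}N$ be a simple closed curve whose monodromy $g\in\Mod^\circ(Z)$ has finite order. Over $\gamma$, the bundle $X_N$ contains the mapping torus $H$ of $g|_{Z_g}$. Reglue along $H$ by an element $z\in L(g)$, acting on each fiber.

\smallskip
\emph{Annular twist.} Take an immersed loop in $\operatorname{int}F$ and a continuous family of co-oriented curves in the fibers over it. At each double point, the two curves must be either distinct and disjoint, or equal with opposite co-orientations. Thin annuli on the positive sides of the curves then sweep out an embedded hypersurface $H\cong T^2\times[0,1]$. Reglue along $H$ by a fiberwise Dehn twist or its inverse.

\smallskip
Each move produces a new $S$-bundle and changes nothing near $\partial F$. Hence it produces a new Lefschetz fibration.

\begin{prop}\label{prop-moves}
Lefschetz fibrations related by one of these moves are Luttinger equivalent.
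\end{prop}

\begin{proof}
We construct a fiber form that is standard near $H$.

Near a co-oriented closed geodesic of length $\ell$, use coordinates $x\in\R/\Z$ along the geodesic and $y=\ell\sinh r$, where $r$ is the signed distance. The area form is $dy\wedge dx$. In the associated orthonormal frame, the Levi-Civita connection form is $y\,dx$, up to sign. For a shear, we take $H=\{y=y_0\}$ with $y_0>0$ small, and let $x$ be the circle coordinate of the trivialization. For an annular twist, we take $H=\{y_0\leq y\leq2y_0\}$. After a fiberwise isotopy, such coordinates also describe the collar of the horizontal boundary.

For a periodic twist, fix a $g$-invariant metric on $Z$ with boundary geodesics of length one. Choose the fiberwise metric so that, near $\gamma$, the domains $Z_q$ form the flat bundle of this metric. This is possible because, by Fenchel--Nielsen coordinates, the metrics on a fiber that are prescribed on disjoint domains, with matching boundary lengths, form a contractible space.

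Using a partition of unity, choose a unitary connection on the vertical tangent bundle over $F$ that restricts to the Levi-Civita connection on each fiber. We require it to equal the above form $y\,dx$ near the horizontal boundary, and also near $H$ for a shear or an annular twist. For a periodic twist, we require it to be pulled back from $Z$ in the flat local trivializations near $H$.

The vertical tangent bundle extends to a line bundle on $X$. Extend the connection too, keeping it standard near the horizontal boundary. Let $\zeta$ be its curvature, normalized to restrict to the area form on the fibers over $F$. The integral of $\zeta$ over a component $C$ of a singular fiber is $-2\pi\chi(C\setminus\{\text{node}\})$ plus the area of the attached collars. This is positive, since the vanishing cycle is homotopically nontrivial. By (TG), there is a fiber form $\eta$ equal to $\zeta$ near $H$. Put $\omega=\eta+Kf^*\sigma$.

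For a shear, $\eta=dy\wedge dx$ near $H$, so $\omega|_H$ is the pullback of $K\sigma$ to $N'\times S^1$. We may assume that $\phi$ preserves $\iota^*\sigma$.

For either twist, $\omega|_H=\eta|_H$. The flat suspension flow is a free circle action on $H$, and $\eta|_H$ is pulled back from an area form on the quotient. This quotient is $Z_g/\langle g\rangle$ or an annulus. We may assume that the fiberwise gluing map preserves area.

In all cases the gluing map satisfies the hypotheses of Lemma~\ref{lem-reglue}. Its product extension to a collar preserves both $\eta$ and $f^*\sigma$, and is compatible with the new projection $f'$. Therefore the reglued symplectic form is $\eta'+K{f'}^*\sigma$, where $\eta'$ is a fiber form for $f'$. For large $K$ this is the symplectic structure of the new fibration.
\end{proof}

It remains to show that our bundles over $F$ form finitely many classes under isomorphisms and the three moves.

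\subsection{Shortening a block}

A \emph{label} at a point $q$ of a block is a vertex of $\C(Z_q)$. Labels at the two ends of an edge are compared by transport along that edge.

\begin{prop}\label{prop-short}
Let $N$ be a block with $\xi(Z)\geq1$. Suppose that $\partial N$ has $m$ labeled points, at least three on each component, and that consecutive labels intersect at most $K$ times. After periodic twists in $N$, the labeling extends to a triangulation of $N$ whose boundary vertices are the given points. The number of triangles and the intersection numbers of adjacent labels are bounded in terms of $S$, $m$, $K$ and the topological type of $N$.
\end{prop}

The triangulation need not be simplicial.

\begin{proof}
A \emph{net} is a graph in $N$ that contains $\partial N$, has an open disk as complement, and has a label at each vertex. Its boundary vertices are the given labeled points, and its interior vertices have valence at least three. The length $|e|$ of an edge is the distance between its end labels. The length of the net is the sum over its interior edges. If the valence condition fails, we can restore it without increasing the length, by deleting free edges and erasing vertices of valence two.

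Choose a net of minimal length, among all nets in all bundles obtained by periodic twists in $N$. We show that its edges have bounded length. The proposition then follows: subdivide the interior edges along geodesics of $\C(Z)$, and apply Lemma~\ref{lem-fill} to the complementary polygon.

By an Euler characteristic count, the polygon has a bounded number $s$ of sides. Choose a geodesic for each edge and trivialize the bundle over the polygon. We obtain a geodesic polygon in $\C(Z)$, each side of which lies within $s\delta$ of the union of the others. Put $\epsilon=(s+2)\delta$, and let $\ell$ be a large constant.

Suppose that an interior edge $e$ has $|e|\geq(s+2)\ell$. Let $c\colon[0,|e|]\to\C(Z)$ be the geodesic of one of its sides. Take $s$ points on $c$, spaced $\ell$ apart and at least $\ell$ from the ends. Two of them are within $s\delta$ of the same other side. Hence there is an interval $I$ of length at least $\ell$, at distance at least $\ell$ from the ends, such that $c(I)$ lies within $\epsilon$ of a single other side. For large $\ell$, this side belongs to an interior edge $e'$.

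\smallskip
\emph{Case 1: $e'\neq e$.} Join a point of $c(I)$ to the other side by a new edge of length at most $\epsilon$. This cuts the polygon into two faces, and it cuts $e$ into two parts of length at least $\ell$. The second side of $e$ lies in a single face, so one of these parts separates different faces. Deleting it gives a shorter net, a contradiction.

\smallskip
\emph{Case 2: $e'=e$.} Let $\gamma$ be the simple closed curve that crosses the net exactly once, in $e$. The second side of $e$ is $gc$, where $g\in\Mod^\circ(Z)$ is the monodromy of $\gamma$, suitably oriented. For each $t\in I$ there is $t'$ with $d(c(t),gc(t'))\leq\epsilon$.

Join these two points by a new edge. Since $N$ is orientable, the part of $e$ between $t$ and $t'$ separates the two new faces and can be deleted. Minimality gives $|t-t'|\leq\epsilon$. Thus $g$ moves every vertex of $c(I)$ by at most $2\epsilon$.

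We claim that $g$ has finite order. Take $R_0$ and $M$ from (C1) for $r=4\delta$. Let $0\leq j\leq M$, and let $t\in I$ be more than $2M\epsilon+2\delta$ from the ends of $I$. Since $g^j$ moves the ends of $c(I)$ by at most $2M\epsilon$, the point $g^jc(t)$ is within $2\delta$ of some $c(t_j)$. The $\pm j$-th powers of the Dehn twist about $\gamma$ carry the net to nets in which only $e$ has changed. Minimality gives
\begin{align*}
|e|&\leq d\bigl(c(0),g^jc(|e|)\bigr)\leq t_j+2\delta+|e|-t,\\
|e|&\leq d\bigl(g^jc(0),c(|e|)\bigr)\leq t+2\delta+|e|-t_j.
\end{align*}
Hence $|t_j-t|\leq2\delta$, and $g^j$ moves $c(t)$ by at most $4\delta$. For large $\ell$ this applies to two values of $t$ that are $R_0$ apart. By (C1), two of the elements $g^0,\dots,g^M$ coincide, which proves the claim.

Let $t_1<t_2$ be the ends of $I$, and take $R$ from Lemma~\ref{lem-periodic} for $r=2\epsilon$. There is $z\in L(g)$ with $d(c(t_1),zc(t_2))\leq R$. A periodic twist along $\gamma$ by $z^{\pm1}$ changes the length of $e$ to
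$$d\bigl(c(0),zc(|e|)\bigr)\leq|e|-(t_2-t_1)+R,$$
and leaves the other lengths unchanged. For $\ell>R$ this again contradicts minimality.
\end{proof}

\subsection{Systems of curves}

A \emph{system} on a bundle over $F$ consists of a simplicial triangulation $\Delta$ of $F$ and a finite set of \emph{patches}. A patch is a closed triangle of $\Delta$ together with a curve in the fiber over it. Let $m(p)$ be the set of curves carried by the patches that contain $p$. For $p\in\partial F$ we require that $m(p)$ \emph{fills}, meaning that every non-peripheral curve crosses a curve of $m(p)$.

The \emph{size} of the system is the largest of the number of simplices, the number of patches, and the numbers $i(a,a')$ for $a,a'\in m(p)$. A domain is \emph{free} at $p$ if no curve of $m(p)$ cuts it. The \emph{level} of the system is the largest complexity of a free domain, or $0$ if there is none.

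The maximal free domains at $p$ come from the complementary regions of the geodesics in $m(p)$. In particular, they have disjoint interiors, and there are at most $|\chi(S)|$ of them.

\begin{prop}\label{prop-step}
Let a bundle have a system of level $k\geq1$ and size at most $D$. After periodic twists and shears, it has a system of level at most $k-1$ whose size is bounded in terms of $S$, $F$ and $D$.
\end{prop}

\begin{proof}
Up to isomorphism there are finitely many possibilities for $\Delta$, so we fix one.

\smallskip
\emph{Step 1: the blocks.} Let $\widehat F\to F$ be the covering space of pairs $(p,Z)$, where $Z$ is a domain of complexity $k$ in the fiber over $p$. The pairs for which $Z$ is not free form a subcomplex $U$, which contains everything over $\partial F$. A free domain of complexity $k$ is maximal. Hence $\widehat F\setminus U$ consists of boundedly many open simplices, and its points over the same $p$ represent domains with disjoint interiors.

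Enlarge each patch to its simplicial neighborhood in the second barycentric subdivision, and write $m^+(p)\supset m(p)$ for the resulting sets of curves. Two enlarged patches meet only near a common face of the original triangles. So intersection numbers within $m^+(p)$ are still at most $D$.

Let $N\subset\widehat F\setminus U$ be the closure of the complement of the corresponding regular neighborhood of $U$. Then $N$ is a compact surface, and its components are blocks. Its interior consists of the pairs $(p,Z)$ such that no curve of $m^+(p)$ cuts $Z$. There are finitely many possibilities for the simplicial immersion $N\to F$.

\smallskip
\emph{Step 2: labels on the boundary.} Each edge $J$ of $\partial N$ lies over an enlarged patch whose curve $a_J$ cuts $Z$. Let $b_J$ be a projection of $a_J$ to $Z$.

At a point $(p,Z)$ of $J$, the domain $Z$ is a maximal free domain for $m(p)$. Its non-peripheral boundary curves are therefore boundary curves of a regular neighborhood of $\bigcup m(p)$. It follows that $i(\partial Z,a)$ is bounded for all $a\in m^+(p)$. By (C4), so is $i(b_J,a)$. A second application of (C4) bounds $i(b_J,b_{J'})$ for adjacent edges $J$ and $J'$. We label the midpoint of $J$ by $b_J$.

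\smallskip
\emph{Step 3: regluing.} Apply Proposition~\ref{prop-short} to each component of $N$. We obtain a labeled triangulation with boundedly many triangles. Such triangulations form finitely many orbits under $\Mod(N)$, and hence under each subgroup of finite index. Only finitely many coverings $N'\to N$ can occur, since their degrees are bounded. So, after a shear of each component, the triangulation belongs to a fixed finite list of piecewise linear triangulations of $N$.

These moves take place inside the domains $Z$ over the interior of $N$, which the curves of $m^+$ miss. Thus the enlarged patches survive, with the same intersection numbers and free domains. For the same reason, moves in one component do not affect the other components.

\smallskip
\emph{Step 4: new patches.} Divide each triangle of $N$ into three quadrilaterals, one at each corner, and let each quadrilateral carry the label of its corner. We arrange that those labeled by the midpoint of $J$ meet $\partial N$ exactly in $J$. Map all the quadrilaterals to $F$ and add them to the enlarged patches. Finitely many configurations occur, so a triangulation of $F$ of bounded size subdivides all these regions into patches.

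We check the intersection numbers over a point $p$. Two new curves that come from the same point of $N$ are equal or are adjacent labels. Two new curves that come from different points of $N$ lie in disjoint domains. A new curve at an interior point of $N$ misses $m^+(p)$. A new curve at a boundary point is some $b_J$, which was treated in Step 2. Hence the new system has bounded size.

Finally, a domain of complexity at least $k$ that is free for $m^+(p)$ is a point of $N$, and so it contains one of the new curves. The level is therefore at most $k-1$.
\end{proof}

\begin{prop}\label{prop-last}
The bundles that have a system of level $0$ and size at most $D$ form finitely many classes under isomorphisms and annular twists.
\end{prop}

\begin{proof}
Again we fix $\Delta$. The set $m(p)$ is constant on each open simplex $\tau$, and $m(\tau)\subset m(\rho)$ when $\rho$ is a face of $\tau$. Call a curve \emph{free} at $\tau$ if it is disjoint from all curves of $m(\tau)$. Two intersecting free curves would fill a free domain of positive complexity, so the free curves are pairwise disjoint. Let $\mathcal T(\tau)$ be the free abelian group generated by their Dehn twists. It has finite index in the stabilizer of $m(\tau)$, because the complementary regions of $m(\tau)$ are disks, annuli and pairs of pants.

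Identify the fiber over each $\tau$ with $S$, so that $m(\tau)$ becomes one of finitely many standard sets of curves. For a face $\rho$ of $\tau$, the transition $t_{\rho\tau}\in\Mod(S)$ carries the standard set of $\tau$ into that of $\rho$. There are thus finitely many possibilities for the coset $t_{\rho\tau}\mathcal T(\tau)$. It suffices to consider bundles for which all the standard sets and all these cosets agree with those of a fixed bundle $X_0$.

The transitions of such a bundle $X$ are $t_{\rho\tau}u_{\rho\tau}$, where $t_{\rho\tau}$ are those of $X_0$ and $u_{\rho\tau}\in\mathcal T(\tau)$. The cocycle conditions for the two bundles say that $u$ is a \v Cech $1$-cocycle, for the cover by open stars, with values in the abelian sheaf $\mathcal T$. Its cohomology class determines $X$ up to isomorphism.

Let $N$ be the surface of pairs $(p,c)$, where $c$ is a free curve at $p$ in $X_0$. It is open in the covering space of curves. If $\iota\colon N\to F$ is the projection, then $\mathcal T=\iota_!\Z$. Hence
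$$[u]\in H^1(F;\mathcal T)=H^1_c(N;\Z).$$

Over $\partial F$, only peripheral curves are free. Along a component of $\partial F$, the monodromies of $X$ and $X_0$ therefore differ by a product of boundary twists. These monodromies are conjugate. Since fractional Dehn twist coefficients are invariant under conjugation, and boundary twists shift them by their exponents~\cite{HKM}, the product is trivial. So $[u]$ vanishes on $\partial N$ and comes from a class
$$\alpha(X)\in H^1_c(\operatorname{int}N;\Z)\cong H_1(N;\Z).$$
This group is finitely generated.

Let $N'\to N$ be the double covering given by the co-orientations of $c$. A simple closed curve in the interior of $N'$ defines an annular twist. This twist preserves the data fixed above, and changes $\alpha(X)$ by plus or minus the image of the curve in $H_1(N;\Z)$. These images generate a subgroup containing $2H_1(N;\Z)$. Thus two bundles whose classes agree modulo $2$ are related by annular twists.
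\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Over a collar of $\partial F$, all our bundles are isomorphic to one fixed bundle. Choose patches in this collar whose curves fill at every point of $\partial F$, and use no other patches. This gives each bundle a system of the same size, and of level at most $\xi(S)$.

Applying Proposition~\ref{prop-step} at most $\xi(S)$ times, we reach a system of level $0$ whose size is bounded independently of the bundle. By Proposition~\ref{prop-last}, the bundles form finitely many classes under isomorphisms and moves. A bundle over $F$ determines its Lefschetz fibration, so Proposition~\ref{prop-moves} completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm1} and~\ref{thm3}}

Let $S$ be a disk with holes and $\varphi\in\Mod(S)$. Capping all holes but the $i$-th gives a homomorphism $\mu_i\colon\Mod(S)\to\Z$. Its value on a positive Dehn twist is $1$ if the curve encloses the $i$-th hole, and $0$ otherwise. Every homotopically nontrivial curve encloses some hole. Hence, as observed in~\cite{Kal,Pla}, a positive factorization of $\varphi$ has length at most $\sum_i\mu_i(\varphi)$.

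\begin{proof}[Proof of Theorem~\ref{thm1} and Corollary~\ref{cor}]
Choose a planar open book $(S,\varphi)$ that supports the contact structure. After stabilizing, we may assume that $\chi(S)<0$. By~\cite[Theorem 1]{Wen}, every minimal symplectic filling is deformation equivalent to the filling given by a positive factorization of $\varphi$. The lengths of these factorizations are bounded, so Theorem~\ref{thm2}(2) applies.

The contact structures in Corollary~\ref{cor} are planar~\cite{GM,PS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The disk and the annulus are trivial cases, so let $\chi(S)<0$. We may fix the length of the factorization. An isomorphism of bundles over $F$ changes the factorization by Hurwitz moves and by a partial conjugation with $j=n$. By Section 3, it suffices to express the three moves as partial conjugations.

A domain determines a partition of the boundary components of $S$, according to its complementary regions. Distinct disjoint domains determine different partitions, whereas the monodromy preserves the partition. Hence every block is embedded in $F$. Similarly, a co-oriented curve is distinguished from the other co-oriented curves disjoint from it by the boundary components on its positive side. So the loop of an annular twist is embedded, and the covering $N'\to N$ in a shear is trivial.

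Consequently, each twist reglues the bundle along the preimage of a simple closed curve $\gamma\subset F$, by a mapping class that commutes with the monodromy of $\gamma$. A shear is a composition of shears by Dehn twists about curves $\gamma\subset N$ and their inverses. In the chosen trivialization of $H$, the monodromy of such a curve is a product $zz'$, where $z$ is supported in $Z$ and $z'$ in its complement. The shear is then the regluing over $\gamma$ by $z^{\pm1}$, which commutes with $zz'$.

Finally, $\gamma$ bounds a disk in $B$. After Hurwitz moves, the critical values in this disk correspond to the first $j$ factors. The regluing is then a partial conjugation, or is trivial if $j=0$.
\end{proof}

\begin{remark}
Theorem~\ref{thm3} also applies to the symplectic line arrangements used in~\cite{CP,Sta}. The braid monodromy of an arrangement of $d$ lines factors the full twist in the pure braid group into Dehn twists, one for each intersection point. Replacing the strands by holes gives a positive factorization of one of finitely many mapping classes. Hence, for each $d$, these braid monodromies form finitely many classes under Hurwitz moves and partial conjugations.
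\end{remark}

\end{document}
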